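\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\B}{\mathrm B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\epsilon}
\newcommand{\jj}{\langle J\rangle}

\begin{document}

\title{Helically symmetric black hole binaries exist}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the vacuum Einstein equations have solutions in which two or more black holes, with any prescribed mass ratios, move on exactly circular orbits. The symmetry holds across the light cylinder and arbitrarily far into the wave zone. Such motion occurs, for any prescribed number of revolutions, in developments of asymptotically flat initial data.
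\end{abstract}

\tableofcontents

\section{Introduction}

An isolated gravitating system is not expected to be able to oscillate periodically. One instance of this was proved by Chru\'sciel, Nguyen, Tod and Vasy \cite{CNTV}: on an asymptotically flat end with a stationary metric, a Maxwell field cannot undergo a steady duality rotation, and so it inherits the symmetry. Other instances concern the gravitational field itself \cite{GS,BST,AS}. The common reason is that a standing wave which extends to infinity has infinite energy. Accordingly, the proofs start at infinity and work inwards.

Such arguments leave open whether periodic solutions exist in a large but bounded region. Non-inheriting Maxwell fields certainly exist once asymptotic flatness is dropped; see \cite[Section~2]{CNTV}. For the periodic system of greatest interest, two black holes on circular orbits, the question goes back to Detweiler \cite{Det,BD}. He proposed to describe a binary by a vacuum metric with a \emph{helical} Killing vector, surrounded by standing gravitational waves. This model underlies the quasi-equilibrium theory of binaries, but to our knowledge it has never been shown to have a solution. There are two difficulties. The orbits must be found together with the strong fields of the holes. Moreover the equations change type at the light cylinder, where the Killing vector becomes spacelike.

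We prove here that Detweiler's solutions exist. Given any mass ratio and any radius $R$, measured in units of the light-cylinder radius, we construct slowly moving binaries which are exactly helically symmetric out to radius $R$. Both horizons are bifurcate Killing horizons of the helical vector, and the separation obeys Kepler's law to leading order. The same holds for any number of black holes on a rotating line. It follows that there are asymptotically flat vacuum space-times in which black holes of comparable masses complete any prescribed number of exactly circular orbits. The precise statements are Theorems~\ref{T1} and~\ref{T2}.

The radius $R$ is arbitrary, but it is fixed before the orbital speed is taken to be small. In particular we do not reach the time scale of the inspiral, and we say nothing about fast binaries.

Section~\ref{Shist} discusses earlier work. In Section~\ref{Seq} we set up the equations and state the results. Section~\ref{Snear} solves the problem in the near zone, where it is elliptic. In Section~\ref{Swave} the solution is continued through the light cylinder, and in Section~\ref{Saf} it is embedded in an asymptotically flat space-time.

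\section{Helically symmetric solutions}\label{Shist}

The prototype is due to Schild \cite{Schild}: two point charges can stay on circular orbits if they interact through the half-retarded, half-advanced field. In general relativity, helical binaries have been studied through variational principles and a first law \cite{BD,FUS}, through the reduced field equations \cite{Klein}, and numerically in various approximations \cite{GGB,PSW}. The existence theorems known to us concern linear equations \cite{Torre,BS} or scalar theories of gravity \cite{BHS}. Without orbital motion no equilibrium is to be expected, and stationary asymptotically flat vacuum configurations of several black holes have recently been excluded \cite{HKWX,HLZ}.

The closest rigorous results on orbiting black holes are those of Hintz \cite{Hintz}, who glues a small Kerr black hole along a compact piece of a timelike geodesic in a given space-time. There the mass ratio tends to zero, and no exact symmetry results.

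Several of our tools are borrowed. Stationary horizons are treated by Wick rotation, as in \cite{CDK}. The near zone is handled by the usual scheme for gluing Einstein metrics, in which one solves modulo a cokernel and then identifies the obstruction; compare \cite{Biquard}. We compute the obstruction by surface integrals in the manner of Einstein, Infeld and Hoffmann \cite{EIH}. The linearised uniqueness of Schwarzschild is proved with the cylindrical metric of Agostiniani and Mazzieri \cite{AM}. The last step is a Cauchy--Kovalevskaya argument in a scale of Banach spaces \cite{Nishida}.

What makes that last step go far is the following observation. A slow binary is much smaller than its light cylinder, so at the edge of the near zone its multipoles decay at an arbitrarily fast exponential rate. Solving outwards in the radial variable uses up this decay only at a bounded rate, whatever the type of the equation.

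\section{The equations}\label{Seq}

\subsection{Rotating coordinates}

We choose units in which the angular velocity is one. Put $w(x)=(-x^2,x^1,0)$ and $r=|x|$. In rotating coordinates the Minkowski metric and its helical Killing vector are
\[
 \eta=-dt^2+|dx+w\,dt|^2,\qquad K=\partial_t .
\]
The light cylinder is $\{|w|=1\}$. We call a tensor field \emph{invariant} if its Lie derivative along $K$ vanishes. Such a field is $2\pi$-periodic in inertial time. We call it \emph{admissible} if it is also preserved by the two reflections
\begin{equation}\label{refl}
 x^3\mapsto -x^3,\qquad (t,x^2)\mapsto(-t,-x^2).
\end{equation}
The second reflection exchanges incoming and outgoing waves.

An invariant tensor is determined by its components at $t=0$ in the coframe $(dt,dx+w\,dt)$, which there agrees with the inertial coframe. On these components the inertial time derivative acts as $-\cL$, where $\cL$ is the Lie derivative along $w$. The flat wave operator becomes
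\[
 \Box=\Delta-\cL^2,\qquad \Delta=\partial_1^2+\partial_2^2+\partial_3^2 .
\]
It is elliptic for $|w|<1$ and hyperbolic for $|w|>1$.

For a metric $g$ write
\[
 \B_gu=\dv_gu-\tfrac12 d\tr_gu,\qquad (\delta_g^*\cV)_{\mu\nu}=\nabla_{(\mu}\cV_{\nu)},
\]
and let $\Delta_L=-\nabla^\mu\nabla_\mu+\dots$ be the Lichnerowicz operator. We shall use
\begin{equation}\label{ident}
 D\Ric_g=\tfrac12\Delta_L+\delta_g^*\B_g,\qquad
 \B_g\delta_g^*=\tfrac12(\nabla^\mu\nabla_\mu+\Ric),\qquad \B_g\Ric(g)=0 .
\end{equation}

\subsection{Horizons}\label{Shor}

The Schwarzschild metric of mass $M$ is
\[
 s=-V^2dt^2+\psi^4|dx|^2,\qquad V=\frac{2r-M}{2r+M},\quad \psi=1+\frac M{2r},\quad r>\frac M2 .
\]
The substitution $t=-i\tau$, with $\tau$ of period $8\pi M$, turns it into a Riemannian metric on $\R^2\times S^2$. Here $\partial_\tau$ rotates the factor $\R^2$, on which we use Cartesian coordinates $y$. A real $t$-independent tensor is called \emph{regular} if the same substitution turns it into a smooth, possibly complex, tensor on $\R^2\times S^2$. Near a horizon all norms and calculations refer to these Wick transforms. The Ricci operator commutes with the transformation.

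Suppose that a regular vacuum metric is close to $s$ and has an analytic Wick transform. Replacing $y^2$ by $iy^2$ then gives a real analytic Lorentzian vacuum extension. In it $\partial_t$ has a bifurcate Killing horizon with surface gravity $1/(4M)$, and $y\mapsto-y$ is an isometry.

\subsection{Statement of the results}

Fix $N\ge2$ and $m_1,\dots,m_N>0$. On the set $\{\alpha_1<\dots<\alpha_N\}$ the function
\[
 \cU(\alpha)=\frac12\sum_i m_i\alpha_i^2+\sum_{i<j}\frac{m_im_j}{|\alpha_i-\alpha_j|}
\]
is proper and has positive definite Hessian. It therefore has a unique critical point $\alpha^*$. This is the Euler--Moulton configuration of Newtonian point masses rotating on a line. For $N=2$ it satisfies $(\alpha_2^*-\alpha_1^*)^3=m_1+m_2$.

Let $\alpha$ range over a small closed ball around $\alpha^*$, and let $\ep>0$ be small. Set
\[
 a_i=(\ep\alpha_i,0,0),\quad M_i=\ep^3m_i,\quad r_i=|x-a_i|,\quad \varrho=\min_i r_i ,
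\]
\[
 w_i=w(a_i),\qquad t_i=t-w_i\cdot(x-a_i),\qquad \vartheta_i=dx+(w-w_i)\,dt_i .
\]
Thus the orbital speeds $|w_i|$ are $O(\ep)$. Let $V_i,\psi_i$ be the Schwarzschild functions of mass $M_i$, evaluated at $r_i$, and put
\[
 s_i=-V_i^2dt_i^2+\psi_i^4|dx|^2,\qquad
 g_i=-V_i^2dt_i^2+\psi_i^4|\vartheta_i|^2,\qquad
 \eta_i=-dt_i^2+|\vartheta_i|^2 .
\]
The metric $g_i$ is Schwarzschild in coordinates rotating about $a_i$, and $\eta_i$ is flat. With $h_i=g_i-\eta_i$, our approximate solution is
\[
 g_0=\begin{cases}\eta+\sum_jh_j&\text{where all } r_i\ge 2M_i,\\ s_i&\text{where } M_i/2<r_i\le M_i .\end{cases}
\]
In between we interpolate with a fixed cut-off function of $r_i/M_i$. This metric is admissible. Regularity at the $i$-th horizon will always refer to $s_i$. We abbreviate $\B_{g_0}$ and $\delta^*_{g_0}$ to $\B_0$ and $\delta_0^*$.

\begin{theorem}\label{T1}
Let $N\ge2$, $m_1,\dots,m_N>0$ and $R>2$ be given. For every sufficiently small $\ep>0$ there exist $\alpha=\alpha^*+O(\ep^{1/4})$ and a smooth admissible Lorentzian metric $g$ on
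\[
 \cM=\R\times\{\,r\le R,\ r_i>M_i/2\ \text{for all } i\,\}
\]
with the following properties.
\begin{enumerate}
\item $\Ric(g)=0$.
\item At each sphere $r_i=M_i/2$ the metric extends analytically through a bifurcate Killing horizon of $K$, with surface gravity $1/(4M_i)$ and area $16\pi M_i^2(1+O(\ep^{7/4}))$.
\item $|g-g_0|\le C\ep^4\varrho^{-3/4}$. For $1\le r\le R$ we have, in every $C^k$ norm,
\begin{equation}\label{far}
 g=\eta+\frac{2M}{r}\big(dt^2+|dx+w\,dt|^2\big)+O(\ep^4),\qquad M=\sum_iM_i .
\end{equation}
\end{enumerate}
In particular $K$ is timelike where $|w|\le1-C\ep^3$ and spacelike where $|w|\ge1+C\ep^3$.
\end{theorem}

\begin{theorem}\label{T2}
In the situation of Theorem~\ref{T1} there is a smooth complete vacuum initial data set with two ends, each exactly Schwarzschildean with mass $M(1+O(\ep^{1/2}))$, whose maximal globally hyperbolic development contains an isometric copy of
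\[
 \cM\cap\{|t|\le R/4,\ r\le R/2\}.
\]
\end{theorem}

In this region the black holes make $R/(4\pi)$ revolutions.

\section{Near zone}\label{Snear}

Here we work in a ball $\{r\le r_0\}$, where $r_0<1/2$ is a small absolute constant. Our aim is the following result. The norm and the space $\cZ$ are defined below.

\begin{theorem}\label{Tnear}
For small $\ep$ there exist $\alpha=\alpha^*+O(\ep^{1/4})$ and a regular admissible tensor $u$ on $\{r\le r_0\}$ such that
\[
 \Ric(g_0+u)=0,\qquad \B_0u=0,\qquad u|_{r=r_0}\in\cZ,\qquad \|u\|_{8,3/4}\le C\ep^4 .
\]
\end{theorem}

In outline, the argument is as follows. The gauge-fixed linearised operator is uniformly invertible, except for the modes which translate the holes. The reflections \eqref{refl} leave one such mode for each hole, so we can solve the equations up to $N$ multipliers $\lambda_i$. We then compute the flux of the Einstein tensor through a surface around each hole in two ways. The Bianchi identity shows that it is essentially $\lambda_i$. A direct calculation shows that it is essentially the Newtonian force in the rotating frame. Adjusting $\alpha$ makes it vanish.

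\subsection{Preliminaries}

We write $f=O_*(A)$ if $|\partial^kf|\le C_kA\varrho^{-k}$ for all $k$. Cover the near zone by three kinds of charts:
\begin{itemize}
\item the four-dimensional Wick-rotated regions $\{r_i\le M_i\}$;
\item the shell $\{r_0/2\le r\le r_0\}$;
\item balls in $\R^3$ of radius a small fixed multiple of $\varrho$.
\end{itemize}
Rescale each chart to unit size, without rescaling the components of tensors. Let $\|u\|_{k,\delta}$ be the supremum over the charts of $\varrho^\delta$ times the $H^k$ norm of the components. All estimates are uniform in $\ep$ and $\alpha$.

\begin{lemma}\label{Lerr}
On every fixed ball, $\Ric(g_0)=O_*(\ep^4\varrho^{-2}+\ep^5\varrho^{-3})$. Hence $\|\Ric(g_0)\|_{6,11/4}\le C\ep^4$.
\end{lemma}

\begin{proof}
The terms of first order in $(x,\ep)$ agree in $\eta$ and $\eta_j$, and the two metrics coincide when $\ep=0$. Therefore
\[
 \eta-\eta_j=O_*\big(\ep(\ep+r_j)\big),\qquad h_j=O_*(\ep^3/r_j).
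\]
If $p=O_*(A)$ and $p'=O_*(A')$, then
\begin{equation}\label{second}
 \Ric(\bar g+p+p')-\Ric(\bar g+p)-\Ric(\bar g+p')+\Ric(\bar g)=O_*(AA'\varrho^{-2}),
\end{equation}
provided that the intermediate metrics and their inverses are $O_*(1)$. Take $\bar g=\eta_j$, $p=\eta-\eta_j$ and $p'=h_j$. The last three metrics on the left are Ricci flat, so $\Ric(\eta+h_j)$ obeys the claimed bound.

By \eqref{second} again, the cross terms between $h_j$ and $h_k$ contribute $\ep^6(r_jr_k)^{-1}\varrho^{-2}\le C\ep^5\varrho^{-3}$. In the interpolation region $\varrho\sim\ep^3$ and $g_0-s_i=O_*(\ep^2)$, which gives the same bound.
\end{proof}

\subsection{The boundary condition}

We need a boundary condition that includes $\B_0u=0$ and commutes with rotations. In this subsection components are inertial, and $\hat u=u-\frac12(\tr_\eta u)\eta$. Thus
\[
 (\B_\eta u)_\mu=\partial_j\hat u_{j\mu}+(\cL\hat u)_{0\mu}.
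\]

\begin{lemma}\label{LH}
There is a linear map $\cH$, commuting with $O(3)$ and with time reversal, which takes a covector field $f_\mu$ on the unit sphere to a symmetric tensor $u=\cH f$ with harmonic components in the unit ball, such that $\partial_j\hat u_{j\mu}=f_\mu$ on the sphere. If the $f_\mu$ are spherical harmonics of degree $\ell$, then $u$ is homogeneous of degree $\ell+1$ and
\[
 \|u\|_{L^2(S^2)}\le C(1+\ell)^{-1}\|f\|_{L^2(S^2)} .
\]
\end{lemma}

\begin{proof}
Regard the $f_\mu$ as homogeneous harmonic polynomials of degree $\ell$. For such a polynomial $p$ put
\[
 A_jp=x^jp-\frac{r^2\partial_jp}{2\ell+1}.
\]
This is the harmonic part of $x^jp$, so $A_j$ has norm at most one in $L^2(S^2)$. Direct differentiation gives, on polynomials of degree $\ell$,
\[
 \partial_jA_j=c_\ell:=\ell+3-\frac{2\ell}{2\ell+1},\qquad
 \partial_jA_k=\delta_{jk}+A_k\partial_j-\frac2{2\ell+1}A_j\partial_k .
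\]
Use the Fischer product, for which multiplication by $x^j$ is adjoint to $\partial_j$. On harmonic polynomials of a fixed degree it is a multiple of the $L^2(S^2)$ product. For it $A_j=\partial_j^*$ and $\sum_j|\partial_jp|^2=\ell|p|^2$. Hence, for a triple $p=(p_k)$,
\[
 \langle p_k,\partial_jA_kp_j\rangle\ge|p|^2+|\partial_jp_j|^2-\frac{2\ell}{2\ell+1}|p|^2\ge0 .
\]
The operator $(Tp)_k=\partial_j(A_jp_k+A_kp_j)$ is therefore bounded below by $c_\ell\ge\ell+2$. It suffices to set $p=T^{-1}(f_k)$ and
\[
 \hat u_{00}=0,\qquad \hat u_{0j}=c_\ell^{-1}A_jf_0,\qquad \hat u_{jk}=A_jp_k+A_kp_j .\qedhere
\]
\end{proof}

Transport $\cH$ to the ball of radius $r_0$ by dilation, and let $\cZ$ be the space of boundary values of its range. The static problem
\begin{equation}\label{static}
 \Delta u=F,\qquad u|_{r=r_0}\in\cZ,\qquad \partial_j\hat u_{j\mu}|_{r=r_0}=f_\mu
\end{equation}
has the unique solution
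\begin{equation}\label{formula}
 u=u_D+\cH\big(f-\partial_j(\hat u_D)_{j\,\cdot}|_{r=r_0}\big),
\end{equation}
where $u_D$ solves the Dirichlet problem. The Dirichlet Laplacian is invertible on the punctured ball with the weight $r^{-3/4}$, because $0<3/4<1$. After rescaling to the unit ball, the terms in $\Box$ and $\B_\eta$ which contain $\cL$ have relative size $O(r_0)$. A Neumann series now gives:

\begin{lemma}\label{Lflat}
Let $r_0$ be small, and take $\varrho=r$ in the norms. The problem
\[
 \Box u=F\ \text{ for } 0<r<r_0,\qquad u|_{r=r_0}\in\cZ,\qquad \B_\eta u|_{r=r_0}=f
\]
has a unique solution with
\[
 \|u\|_{8,3/4}\le C\big(\|F\|_{6,11/4}+\|f\|_{H^{13/2}}\big).
\]
The Dirichlet problem for $\Box$ on covector fields is likewise uniquely solvable with this weight.
\end{lemma}

\subsection{Linearisation at the Schwarzschild metric}

The functions $f^a=x^a(1+M^2/4r^2)$, $a=1,2,3$, are harmonic for $s$. Their Hessians $\nabla^2f^a$ are non-zero, regular, trace-free, divergence-free and $O_*(r^{-2})$, and they are annihilated by $\Delta_L$.

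\begin{lemma}\label{Lker}
Let $u$ be a regular $t$-independent solution of $\Delta_Lu=0$ on the Schwarzschild exterior, with $u=O_*(r^{-3/4})$. Then $u$ is a linear combination of the $\nabla^2f^a$.
\end{lemma}

\begin{proof}
We work on $\R^2\times S^2$ with $2M=1$, and may take $u$ real. The covector $\B_su$ is harmonic and decays, so it vanishes by the maximum principle. By \eqref{ident}, $u$ solves the linearised vacuum equations. We first show that $u=\delta^*\xi$ for a smooth $\tau$-independent $\xi$, treating separately the parts of $u$ which are odd and even under $\tau\mapsto-\tau$.

\emph{Odd part.} It has the form $V^2(A\otimes d\tau+d\tau\otimes A)$, where $A$ is a one-form on the quotient with metric $\gamma=\psi^4|dx|^2$. The equation is $\dv_\gamma(V^3dA)=0$. Multiply by $A$ and integrate. The boundary terms vanish, so $dA=0$. Then $A=d\beta$, and this part is the Lie derivative of $s$ along $\beta\,\partial_\tau$.

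\emph{Even part.} This is a linearised static solution. For a static vacuum metric $V^2d\tau^2+\gamma$ put
\[
 \tilde\gamma=(1-V^2)^2\gamma,\qquad \varphi=\log\frac{1+V}{1-V}.
\]
In terms of $\tilde\gamma$ the equations become \cite{AM}
\begin{equation}\label{cyl}
 \Delta\varphi=0,\qquad
 \Ric=\coth\varphi\,\nabla^2\varphi-d\varphi\otimes d\varphi+|d\varphi|^2\tilde\gamma .
\end{equation}
Bochner's formula then gives
\[
 \Delta|d\varphi|^2-\coth\varphi\,\langle d\varphi,d|d\varphi|^2\rangle=2|\nabla^2\varphi|^2 .
\]
Schwarzschild corresponds to the round cylinder $d\varphi^2+\gamma_{S^2}$, with $\varphi\ge0$ and $r\sim e^\varphi$.

Let $\omega$ be the variation of $|d\varphi|^2$. It is gauge invariant, and it satisfies
\[
 \partial_\varphi^2\omega-\coth\varphi\,\partial_\varphi\omega+\Delta_{S^2}\omega=0,\qquad \omega=O(e^{\varphi/4}).
\]
At $\varphi=0$ the function $|d\varphi|$ is twice the surface gravity, which a regular perturbation does not change. So $\omega=0$ there. Each spherical harmonic component satisfies
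\[
 \Big(\frac{\omega_\ell'}{\sinh\varphi}\Big)'=\frac{\ell(\ell+1)}{\sinh\varphi}\,\omega_\ell .
\]
If it is non-zero, it starts as a multiple of $\varphi^2$, which we may take to be positive. Then $\omega_\ell'/\sinh\varphi$ is positive and non-decreasing, and $\omega_\ell$ grows at least like $e^\varphi$. Hence $\omega=0$.

By a gauge transformation along $\nabla V$ we make the variation of $\varphi$ vanish. By a tangential one, obtained by integrating from the horizon, we remove the mixed components of the variation of $\tilde\gamma$. Both vector fields are smooth on $\R^2\times S^2$. Since $\omega=0$, what remains is a family $q(\varphi)$ of symmetric tensors on $S^2$.

The first equation in \eqref{cyl} gives $\tr q'=0$, and the mixed components of the second give $\dv q'=0$. The sphere carries no non-zero tensors with these two properties, so $q'=0$. The tangential components of \eqref{cyl} now say that $q$ preserves the Gauss curvature to first order. Thus $q$ is a Lie derivative of $\gamma_{S^2}$, and the even part is pure gauge as well.

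\emph{The vector field.} We have $u=\delta^*\xi$, and $\B_su=0$ says that $\xi$ is harmonic. Second derivatives of $\xi$ are determined by first derivatives of $\delta^*\xi$, so in Cartesian components
\[
 |\partial^2\xi|\le C\big(r^{-7/4}+r^{-2}|\partial\xi|+r^{-3}|\xi|\big).
\]
Integration along rays shows that $\partial\xi$ is bounded, and then that it converges at infinity. Since $\delta^*\xi\to0$ and $\xi$ does not depend on $\tau$, the limit is a spatial rotation. Subtracting the corresponding Killing vector, we get $\xi=O_*(r^{1/4})$.

The flat Laplacian of $\xi$ is then $O(r^{-11/4})$, so $\xi$ tends to a constant vector. By the maximum principle $\xi$ is a linear combination of $\partial_\tau$ and the $\nabla f^a$.
\end{proof}

Of the three tensors $\nabla^2f^a$, only $\nabla^2f^1$ is preserved by the reflections \eqref{refl}.

\subsection{The reduced equations}

Let $f_i$ be the function $f^1$ of the metric $s_i$. Fix a non-negative cut-off function $\zeta$, supported in $[0,1)$ and equal to one on $[0,3/4]$, and put
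\[
 z_i=M_i^{-1}\zeta(r_i/M_i)\,\nabla^2f_i .
\]
Integrals of invariant quantities are taken over the quotient, with the density $\sqrt{|\det g|}\,d^3x$ of the metric in use. By scaling, the number
\[
 c_0=\int\langle z_i,\nabla^2f_i\rangle_{s_i}>0
\]
is an absolute constant.

\begin{proposition}\label{Plin}
Let $\ep$ be small. For each regular admissible $F$ there are a unique regular admissible $u$ and a unique $\lambda\in\R^N$ such that, with $\Delta_L$ the operator of $g_0$,
\begin{equation}\label{lin}
 \tfrac12\Delta_Lu-\sum_i\lambda_iz_i=F,\qquad u|_{r=r_0}\in\cZ,\qquad \B_0u|_{r=r_0}=0,\qquad \int\langle u,z_i\rangle_{s_i}=0 .
\end{equation}
They satisfy
\begin{equation}\label{linest}
 \|u\|_{8,3/4}+\ep^{9/4}|\lambda|\le C\|F\|_{6,11/4}.
\end{equation}
Moreover, every regular invariant covector field $\cV$ which vanishes at $r=r_0$ satisfies
\begin{equation}\label{vecest}
 \|\cV\|_{7,3/4}\le C\|\B_0\delta_0^*\cV\|_{5,11/4}.
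\end{equation}
\end{proposition}

\begin{proof}
Local elliptic estimates hold uniformly in the rescaled charts. At the boundary they follow from Lemma~\ref{Lflat}, since $g_0-\eta=O(\ep^3)$ there.

Suppose that \eqref{linest} fails along a sequence $\ep\to0$. Normalise the left-hand side to one, so that $F\to0$.

First rescale at the $i$-th hole by $M_i$. A subsequence converges to a solution of $\frac12\Delta_Lu=\lambda z$ on the Schwarzschild exterior, with $u=O_*(r^{-3/4})$. Pair this equation with $\nabla^2f^1$. The boundary terms vanish at infinity, so the limit $\lambda$ is zero. Lemma~\ref{Lker}, admissibility and the last condition in \eqref{lin} then show that the limit $u$ is zero. In particular $\ep^{9/4}|\lambda|\to0$.

By the local estimates there are now charts on which the weighted $L^2$ norm of $u$ stays bounded below. We rescale at these charts and obtain a non-zero limit. There are three possibilities.
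\begin{itemize}
\item If $\varrho\sim\ep^3$ on these charts, we contradict the previous paragraph.
\item If $\ep^3\ll\varrho\ll1$, the components of the limit are harmonic on $\R^3$ minus finitely many points. They are bounded by a multiple of the distance to these points raised to the power $-3/4$. The singularities are removable and the components decay, so they vanish.
\item If $\varrho\sim1$, the limit solves the homogeneous problem of Lemma~\ref{Lflat}, so it vanishes.
\end{itemize}
This proves \eqref{linest}. The proof of \eqref{vecest} is the same, since Schwarzschild carries no decaying harmonic covector fields.

For existence it suffices to show that the index is zero, when the boundary value of $\B_0u$ is included among the data. Deform $g_0$ near the boundary to the non-rotating flat metric. The local estimates persist during the deformation, so the index is constant. Write $u=u_D+\chi\cH f$, where $u_D$ vanishes at $r=r_0$ and $\chi$ cuts off to a neighbourhood of the boundary. Modulo compact operators the deformed system is triangular. Its diagonal entries are a Dirichlet problem of Laplace type and the identity, both of index zero. Finally, \eqref{lin} adds $N$ unknowns and $N$ conditions.
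\end{proof}

We now solve
\begin{equation}\label{reduced}
 \Ric(g)=\delta_0^*\cV+\sum_i\lambda_iz_i,\qquad g=g_0+u,\qquad \cV=\B_0u,
\end{equation}
with the side conditions of \eqref{lin}. By \eqref{ident} this is the equation in \eqref{lin} with $F=-\Ric(g_0)-Q(u)$, where $Q$ is at least quadratic. Since $\varrho\ge c\ep^3$,
\[
 \|Q(u)-Q(u')\|_{6,11/4}\le C\ep^{-9/4}\big(\|u\|_{8,3/4}+\|u'\|_{8,3/4}\big)\|u-u'\|_{8,3/4}
\]
for $u$ and $u'$ of norm $O(\ep^4)$. Lemma~\ref{Lerr} and the contraction principle give a solution with
\begin{equation}\label{usize}
 \|u\|_{8,3/4}\le C\ep^4 .
\end{equation}
Thus $u$ has size $O(\ep^{7/4})$ at the horizons and $O(\ep^{13/4})$ where $\varrho\sim\ep$. The solution depends continuously on $\alpha$, as one sees by identifying the domains through diffeomorphisms which are translations near the holes.

The Bianchi identity gives
\[
 \B_g\delta_0^*\cV=-\sum_i\lambda_i\B_gz_i .
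\]
The operator on the left differs from $\B_0\delta_0^*$ by a relative amount $O(\ep^{7/4})$. As $z_i=O_*(M_i^{-2})$, estimate \eqref{vecest} yields
\begin{equation}\label{Vsize}
 \|\cV\|_{7,3/4}\le C\ep^{-3/4}|\lambda| .
\end{equation}
It remains to arrange that $\lambda=0$.

\subsection{The forces}

Let $\chi_i$ be a fixed cut-off function of $r_i/\ep$, equal to one for $r_i\le c\ep$ and to zero for $r_i\ge2c\ep$. Here $c$ is so small that the balls $\{r_i\le4c\ep\}$ are disjoint. Let $G$ be the Einstein tensor of $g$ in the coordinates $(t,x)$, and define
\[
 \cF_i=\int G^{j1}\,\partial_j\chi_i\,d^3x .
\]

\begin{lemma}\label{LF1}
We have $\cF_i=-c_0\lambda_i+O(\ep^{1/2}|\lambda|)$.
\end{lemma}

\begin{proof}
Let $X=\chi_i\nabla f_i$, with the gradient taken for $s_i$. Since $G$ is divergence-free, $\int\langle G,\nabla X\rangle_g=0$. By regularity there is no boundary term at the horizon.

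Insert \eqref{reduced}. On the support of $X$ both $g$ and $g_0$ differ from $s_i$ by $O(\ep)$, together with their rescaled first derivatives. By \eqref{Vsize}, replacing them by $s_i$ causes an error of at most
\[
 C\ep\int_{r_i\le2c\ep}\ep^{-3/4}|\lambda|\,r_i^{-7/4}\,r_i^{-1}\,d^3x\le C\ep^{1/2}|\lambda| .
\]
On the support of $d\chi_i$ we have $\nabla f_i=\partial_1+O(\ep)$. So the term in which the derivative falls on $\chi_i$ equals $\cF_i$, up to an error of the same size. As $\nabla^2f_i$ is trace-free, we obtain
\[
 0=\cF_i+c_0\lambda_i+\int\chi_i\langle\delta^*\cV,\nabla^2f_i\rangle_{s_i}+O(\ep^{1/2}|\lambda|).
\]
Since $\nabla^2f_i$ is also divergence-free, the remaining integral equals $-\int\nabla^2f_i(\cV,\nabla\chi_i)$. Where $r_i\sim\ep$ we have $|\nabla^2f_i|\le C\ep$ and $|\cV|\le C\ep^{-3/2}|\lambda|$. The integral is therefore $O(\ep^{3/2}|\lambda|)$.
\end{proof}

\begin{lemma}\label{LF2}
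We have $\cF_i=-8\pi\ep^4\,\partial\cU/\partial\alpha_i+O(\ep^{17/4})$.
\end{lemma}

\begin{proof}
We work in the ball $\{r_i\le2c\ep\}$, where each derivative costs a factor $\ep^{-1}$. The plan is to replace the hole by a smooth body with the same flux.

Let $\Phi_i$ be $\ep^2$ times a fixed smooth radial function of $(x-a_i)/\ep$, equal to $M_i/r_i$ for $r_i\ge c\ep/2$. Write $\Delta\Phi_i=-4\pi\sigma_i$, so that $\int\sigma_i=M_i$. Put
\[
 \tilde g_i=-(1-2\Phi_i)dt_i^2+(1+2\Phi_i)|\vartheta_i|^2,\qquad
 \tilde g=\tilde g_i+(\eta-\eta_i)+\sum_{j\ne i}h_j .
\]

On the support of $d\chi_i$ we have $g-\tilde g=O(\ep^{13/4})$ by \eqref{usize}, while $\tilde g$ differs from $-dt^2+|dx|^2$ by $O(\ep)$. With $\tilde G$ the Einstein tensor of $\tilde g$, it follows that
\[
 G-\tilde G=L(g-\tilde g)+O(\ep^{9/4}),
\]
where $L$ is the linearised Einstein operator of $-dt^2+|dx|^2$. For any $t$-independent tensor $k$ one has $\partial_jL(k)^{j1}=0$. Extending $g-\tilde g$ to the whole ball, we see that the term $L(g-\tilde g)$ does not contribute to $\cF_i$. Hence
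\begin{equation}\label{flux}
 \cF_i=-\int\chi_i\,\partial_j\tilde G^{j1}\,d^3x+O(\ep^{17/4}).
\end{equation}

The metric $\tilde g_i$ is a static Newtonian metric written in rotating coordinates. Also $\eta+\sum_{j\ne i}h_j$ has Ricci tensor $O(\ep^2)$ in our ball, by the proof of Lemma~\ref{Lerr}. Using \eqref{second} we conclude that
\[
 \tilde G^{\mu\nu}=8\pi\sigma_i\,n^\mu n^\nu+O(\ep^2),\qquad n=\partial_t-(w-w_i)^k\partial_k .
\]
With $\Phi=\Phi_i+\sum_{j\neq i}M_j/r_j$ we have
\[
 \tilde g_{00}=-1+|w|^2+2\Phi+O(\ep^4),\qquad \tilde g_{0k}=w^k+O(\ep^3),\qquad \tilde g_{jk}=\delta_{jk}+O(\ep^2).
\]
The Christoffel symbols are thus $O(1)$, and
\[
 \tilde\Gamma^1_{\mu\nu}n^\mu n^\nu=-x^1-\partial_1\Phi+l(x-a_i)+O(\ep^2),
\]
where the Coriolis term $l$ is linear. The Bianchi identity for $\tilde g$ now reads
\[
 \partial_j\tilde G^{j1}=8\pi\sigma_i\big(x^1+\partial_1\Phi-l(x-a_i)\big)+O(\ep^2).
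\]

Insert this in \eqref{flux}. The terms with $l$ and $\partial_1\Phi_i$ are odd about $a_i$ and integrate to zero. The other terms in the bracket are harmonic, so the mean value property applies to them. The result is
\[
 \cF_i=-8\pi M_i\Big(a_i^1-\sum_{j\ne i}M_j\frac{a_i^1-a_j^1}{|a_i-a_j|^3}\Big)+O(\ep^{17/4}),
\]
as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tnear}]
The critical point $\alpha^*$ is non-degenerate and $\cF$ is continuous in $\alpha$. By Lemma~\ref{LF2} and Brouwer's theorem, $\cF$ has a zero within distance $C\ep^{1/4}$ of $\alpha^*$. There $\lambda=0$ by Lemma~\ref{LF1}, and then $\cV=0$ by \eqref{Vsize}. Equation \eqref{reduced} becomes $\Ric(g)=0$.
\end{proof}

With $\lambda=0$, the system \eqref{reduced} is elliptic. So $u$ is smooth, and its Wick transform is analytic near the horizons, where $g_0=s_i$. Section~\ref{Shor} and \eqref{usize} give assertion~2 of Theorem~\ref{T1}.

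\section{Wave zone}\label{Swave}

We now extend $u$ from $r\le r_0$ to $r\le R$. Throughout this section components are inertial, and $\partial$ stands for any of $\partial_1,\partial_2,\partial_3,\cL$.

\subsection{Definitions}

The group $SO(3)$ acts on tensor-valued functions on $S^2$, rotating both the point and the spatial indices. Let $f=\sum_{J\ge0}f_J$ be the decomposition by total angular momentum. Write $\|\cdot\|$ for the $L^2(S^2)$ norm, and $\jj=1+J$.

The gradient, the divergence, contractions, $\cL$ and $\cH$ all respect this decomposition. On the $J$-th component, a tangential derivative or $\cL$ has norm at most $C\jj$. For tensors of rank at most two, the Cartesian components of $f_J$ consist of spherical harmonics of degrees $\ell$ with $|\ell-J|\le2$.

For $\sigma\ge0$ set
\[
 |f|_\sigma=\sum_J\jj^2e^{\sigma J}\|f_J\| .
\]
A product $f_Jf'_{J'}$ has components only in the range $|J-J'|\le J''\le J+J'$. Also $\sup|f_J|\le C\jj^{1/2}\|f_J\|$. Hence
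\[
 \sum_{J''}\langle J''\rangle^2\sup_re^{\sigma(r)J''}\|(f_Jf'_{J'})_{J''}\|
 \le C\jj^2\langle J'\rangle^2\sup_r\big(e^{\sigma(r)J}\|f_J\|\big)\sup_r\big(e^{\sigma(r)J'}\|f'_{J'}\|\big)
\]
for any function $\sigma(r)\ge0$. So $|\cdot|_\sigma$ is an algebra norm. It remains one if a supremum over $r$ is inserted inside the sum, or if $J$ is replaced by $\min(J,J_0)$ in the exponent.

Fix a shell $r_1/2\le r\le R$, and let $\ep$ be small compared with $r_1$. Put $h=g_0-\eta$. On the shell, equation \eqref{reduced} with $\lambda=0$ reads
\begin{equation}\label{wave}
 \Box u=2\Ric(g_0)+\cN(h,u).
\end{equation}
Here $\cN$ is built by contractions from $h$, $u$, their derivatives of order at most two, and the inverse metrics. Each of its terms contains at least two factors taken from $h$, $u$ and their derivatives. At least one of these factors involves $u$, and at most one is a second derivative of $u$.

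The tensor $h$ is an explicit analytic expression in $x$ and the $1/r_j$. The Legendre expansion of $1/r_j$ has terms of size $(C\ep/r)^J$. So for any fixed $\sigma$ and small $\ep$, in all the norms just described,
\begin{equation}\label{hsize}
 h,\ \partial h,\ \partial^2h=O(\ep^3),\qquad \Ric(g_0)=O(\ep^4).
\end{equation}
The second bound is the calculation of Lemma~\ref{Lerr}, carried out in the algebra.

\subsection{Decay of the multipoles}

\begin{proposition}\label{Pan}
Given $\sigma_0>0$, for all sufficiently small $\ep$ the solution of Theorem~\ref{Tnear} satisfies
\[
 |u|_{\sigma_0}+|\partial u|_{\sigma_0}\le C(\sigma_0)\,\ep^4\qquad\text{at } r=r_0 .
\]
\end{proposition}

\begin{proof}
Choose $r_1$ so that $\log(r_0/r_1)=10\sigma_0$. For $0\le b\le1/10$ and an integer $J_0$, introduce the weights
\[
 W_J(r)=\max(1,r/r_1)^{\,b\min(J,J_0)},
\]
and the norms, on the ball $\{r\le r_0\}$,
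\begin{align*}
 \|v\|_X&=\sum_J\jj^2\sup_r\,r^{1/2}W_J\sum_{k=0}^2\jj^{2-k}\|(r\partial_r)^kv_J\| ,\\
 \|F\|_Y&=\sum_J\jj^2\sup_r\,r^{5/2}W_J\|F_J\| .
\end{align*}
We claim that bounded solutions of the static problem \eqref{static} satisfy
\begin{equation}\label{XY}
 \|v\|_X\le C\Big(\|F\|_Y+r_0^{3/2}\sum_J\jj^3W_J(r_0)\|f_J\|\Big),
\end{equation}
with an absolute constant $C$.

To see this, use the variable $\log r$. For harmonics of degree $\ell$, the Dirichlet Green function which takes $r^{5/2}F$ to $r^{1/2}v$ is bounded by
\[
 (2\ell+1)^{-1}e^{-(\ell+1/2)|\log r-\log r'|},
\]
and its first derivative is bounded by $2\ell+1$ times this. The logarithmic slope of $W_J$ is at most $(\ell+2)/10\le\frac12(\ell+\frac12)$. So the weight is harmless, and the solution operator gains $\jj^2$. The second radial derivative is read off from the equation. This treats $u_D$ in \eqref{formula}. The harmonic correction is bounded using Lemma~\ref{LH}, since $\cH$ preserves $J$ and $W_J$ is largest at $r_0$. This proves \eqref{XY}.

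The terms of $\Box$ and $\B_\eta$ which contain $\cL$ add at most $Cr_0\|v\|_X$ to the right-hand side. We fix $r_0$, once and for all, so small that they can be absorbed and that Lemma~\ref{Lflat} holds. Then \eqref{XY} is also valid with $F=\Box v$ and $f=\B_\eta v$.

Apply it to $v=\chi u$, where $\chi(r)$ vanishes for $r\le r_1/2$ and equals one for $r\ge r_1$. The norm $\|v\|_X$ is finite, because $u\in H^8$ and $J_0<\infty$. It depends continuously on $b$, and it is $O(\ep^4)$ at $b=0$ by \eqref{usize}.

For $r\le r_1$ the weight equals one, and that region contributes $O(\ep^4)$ to $\|\Box v\|_Y$. For $r\ge r_1$ we use \eqref{wave}, \eqref{hsize} and the algebra property. On the boundary $\B_0u=0$, so $\B_\eta u$ consists of terms bounded by multiples of $h\,\partial u$ and $\partial h\,u$. As long as $\|v\|_X$ is small we obtain
\[
 \|v\|_X\le C\ep^4+C\big(\ep^3+\|v\|_X\big)\|v\|_X ,
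\]
where $C$ depends on $r_1$ but not on $b$ or $J_0$. By continuity $\|v\|_X\le C'\ep^4$ up to $b=1/10$. Letting $J_0\to\infty$ finishes the proof.
\end{proof}

\subsection{Crossing the light cylinder}

On $r_0\le r\le R$ we regard $\Box v=F$ as an evolution equation in $r$:
\[
 \partial_r^2v=-\frac2r\partial_rv-\frac1{r^2}\Delta_{S^2}v+\cL^2v+F .
\]
The quantity $E_J=\jj\|v_J\|+\|\partial_rv_J\|$ satisfies
\[
 \partial_rE_J\le C_1\jj E_J+\|F_J\| ,
\]
where $C_1$ depends only on $r_0$. The type of the equation plays no role in this inequality. Put
\[
 \sigma(r)=1+(C_1+1)(R-r),\qquad \sigma_0=\sigma(r_0),
\]
and
\[
 |\!|\!|v|\!|\!|=\sum_J\jj^2\Big(\sup_re^{\sigma(r)J}E_J+\int_{r_0}^Re^{\sigma(r)J}\big(\jj E_J+\|\partial_r^2v_J\|\big)\,dr\Big).
\]
We have
\[
 \partial_r\big(e^{\sigma J}E_J\big)+Je^{\sigma J}E_J\le C_1e^{\sigma J}E_J+e^{\sigma J}\|F_J\| .
\]
Gronwall's inequality and the equation then give
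\begin{equation}\label{CK}
 |\!|\!|v|\!|\!|\le C\Big(|v(r_0)|_{\sigma_0}+|\partial v(r_0)|_{\sigma_0}+\int_{r_0}^R|F|_{\sigma(r)}\,dr\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1}]
Given $R$, define $\sigma_0$ as above, and take $\ep$ so small that Proposition~\ref{Pan} applies.

The norm $|\!|\!|v|\!|\!|$ controls $v$ and $\partial v$ in $|\cdot|_{\sigma(r)}$ uniformly in $r$. It also controls the integral over $r$ of $|\partial^2v|_{\sigma(r)}$. Each term of $\cN$ contains at most one second derivative of $v$. Therefore, for small $v$ and $v'$,
\[
 \int_{r_0}^R|\cN(h,v)-\cN(h,v')|_{\sigma(r)}\,dr
 \le C\big(\ep^3+|\!|\!|v|\!|\!|+|\!|\!|v'|\!|\!|\big)\,|\!|\!|v-v'|\!|\!| .
\]
By \eqref{hsize}, \eqref{CK} and the contraction principle, \eqref{wave} has a unique small solution on $r_0\le r\le R$ with the Cauchy data of the near-zone solution. Its norm is $O(\ep^4)$, and by uniqueness it is admissible. We again call it $u$.

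Equation \eqref{wave} can be solved for $\partial_r^2u$. Since $\sigma\ge1$, repeated differentiation shows that $u$ is $O(\ep^4)$ in every $C^k$ norm. The bound on $\|v\|_X$ gives the same just inside $r=r_0$. On both sides all radial derivatives at $r_0$ are determined by the Cauchy data, so the two solutions join smoothly.

It remains to check the gauge condition. The covector $\cV=\B_0u$ solves $\B_g\delta_0^*\cV=0$, and it vanishes for $r\le r_0$. By \eqref{ident} this equation has the form $\Box\cV=\cN'\cV$, where $\cN'$ is a linear second-order operator. Its coefficients involve only $u$, $\partial u$ and derivatives of $h$, and are $O(\ep^3)$ in the algebra. Replace $\sigma$ by $\sigma-\frac12$, so that $|\!|\!|\cV|\!|\!|$ is finite. Then \eqref{CK} gives
\[
 |\!|\!|\cV|\!|\!|\le C\ep^3|\!|\!|\cV|\!|\!| .
\]
Hence $\cV=0$, and $\Ric(g)=0$ on all of $\cM$.

Assertion~2 was proved in Section~\ref{Snear}. Assertion~3 follows from the bounds on $u$ and the expansion of the $h_j$ for $r\ge1$.
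\end{proof}

\section{Asymptotically flat completion}\label{Saf}

We use the obstruction-free gluing theorem of Czimek and Rodnianski, in the form proved by Mao, Oh and Tao \cite[Theorem~1.7 and Remark~1.9]{MOT}. For vacuum data on an annulus, let $E$, $P$, $C$, $J$ be the flux integrals which define the ADM energy, momentum, centre of mass and angular momentum, averaged over the spheres of the annulus with a fixed weight. They are linear in the deviation from Euclidean data.

\begin{theorem}[\cite{MOT}]\label{TMOT}
There are $\ep_o,\mu_o>0$ with the following property. Let smooth vacuum data be given on $\{1<r<2\}$ and on $\{32<r<64\}$. Let $\Delta E$, $\Delta P$, $\Delta C$, $\Delta J$ be the outer charges minus the inner ones, and let $\nu$ be the sum of the squared $H^2\times H^1$ distances of the two data sets from Euclidean data. Suppose that
\[
 0<\Delta E<\ep_o^2,\qquad |\Delta P|\le\tfrac12\Delta E,\qquad |\Delta C|+|\Delta J|<\mu_o\Delta E,\qquad \nu<\mu_o\Delta E .
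\]
Then both are restrictions of one smooth vacuum data set on $\{1<r<64\}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T2}]
The function
\[
 T=t-\sum_i\chi_i\,w_i\cdot(x-a_i)
\]
equals $t_i$ near the $i$-th horizon and $t$ away from the holes. Its gradient is timelike on $\cM$. The hypersurface $\Sigma=\{T=0\}$ extends smoothly to the $N$ bifurcation spheres.

Rescale its part $\{R/2<r<R\}$ to the inner annulus of Theorem~\ref{TMOT}. By \eqref{far}, these data differ by $O(\ep^4)$ from the time-symmetric isotropic Schwarzschild data of mass $M$, rescaled in the same way. As outer data take the Schwarzschild data of mass $M+\ep^{7/2}$. Then $\Delta E$ is comparable to $\ep^{7/2}$, the other differences are $O(\ep^4)$, and $\nu=O(\ep^6)$. So Theorem~\ref{TMOT} extends $\Sigma$ to a data set with a Schwarzschildean end.

Double this data set across the bifurcation spheres, reversing the sign of the second fundamental form on the second copy. The result is smooth, because of the isometry $y\mapsto-y$ of Section~\ref{Shor}. It is complete and has two ends.

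Finally, consider a point of $\cM$ with $|t|\le R/4$ and $r\le R/2$, and an inextendible causal curve through it. For $r\ge1$, equation \eqref{far} gives $|dr/dt|\le1+O(\ep^3)$ along the curve. So between the point and $T=0$ the curve stays in $\{r\le0.8R\}$. It cannot leave $\cM$ through a horizon before reaching $T=0$, since $T$ tends to $-\infty$ at the past horizons and to $+\infty$ at the future ones. Hence it meets $\Sigma$.

The region in the theorem therefore lies in the domain of dependence of $\Sigma\cap\{r<R\}$. By \cite{CBG} it embeds isometrically in the maximal globally hyperbolic development of the glued data.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} V.~Agostiniani and L.~Mazzieri, \emph{On the geometry of the level sets of bounded static potentials}, Commun. Math. Phys. \textbf{355} (2017), 261--301.

\bibitem{AS} S.~Alexakis and V.~Schlue, \emph{Non-existence of time-periodic vacuum spacetimes}, J. Differential Geom. \textbf{108} (2018), 1--62.

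\bibitem{PSW} Z.~Andrade et al., \emph{Periodic standing-wave approximation: overview and three-dimensional scalar models}, Phys. Rev. D \textbf{70} (2004), 064001.

\bibitem{BHS} R.~Beig, J.~M.~Heinzle and B.~G.~Schmidt, \emph{Helically symmetric $N$-particle solutions in scalar gravity}, Phys. Rev. Lett. \textbf{98} (2007), 121102.

\bibitem{BS} J.~Bi\v c\'ak and B.~G.~Schmidt, \emph{Helical symmetry in linear systems}, Phys. Rev. D \textbf{76} (2007), 104040.

\bibitem{BST} J.~Bi\v c\'ak, M.~Scholtz and P.~Tod, \emph{On asymptotically flat solutions of Einstein's equations periodic in time: I. Vacuum and electrovacuum solutions}, Class. Quantum Grav. \textbf{27} (2010), 055007.

\bibitem{Biquard} O.~Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. \textbf{192} (2013), 197--252.

\bibitem{BD} J.~K.~Blackburn and S.~Detweiler, \emph{Close black-hole binary systems}, Phys. Rev. D \textbf{46} (1992), 2318--2333.

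\bibitem{CBG} Y.~Choquet-Bruhat and R.~Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Commun. Math. Phys. \textbf{14} (1969), 329--335.

\bibitem{CDK} P.~T.~Chru\'sciel, E.~Delay and P.~Klinger, \emph{Non-singular spacetimes with a negative cosmological constant: IV. Stationary black hole solutions with matter fields}, Class. Quantum Grav. \textbf{35} (2018), 035007.

\bibitem{CNTV} P.~T.~Chru\'sciel, L.~Nguyen, P.~Tod and A.~Vasy, \emph{Asymptotically flat Einstein-Maxwell fields are inheriting}, preprint UWThPh-2017-43 (2018).

\bibitem{Det} S.~Detweiler, \emph{Periodic solutions of the Einstein equations for binary systems}, Phys. Rev. D \textbf{50} (1994), 4929--4943.

\bibitem{EIH} A.~Einstein, L.~Infeld and B.~Hoffmann, \emph{The gravitational equations and the problem of motion}, Ann. of Math. \textbf{39} (1938), 65--100.

\bibitem{FUS} J.~L.~Friedman, K.~Ury\=u and M.~Shibata, \emph{Thermodynamics of binary black holes and neutron stars}, Phys. Rev. D \textbf{65} (2002), 064035.

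\bibitem{GS} G.~W.~Gibbons and J.~M.~Stewart, \emph{Absence of asymptotically flat solutions of Einstein's equations which are periodic and empty near infinity}, in: Classical General Relativity, Cambridge University Press, 1984.

\bibitem{GGB} E.~Gourgoulhon, P.~Grandcl\'ement and S.~Bonazzola, \emph{Binary black holes in circular orbits. I. A global spacetime approach}, Phys. Rev. D \textbf{65} (2002), 044020.

\bibitem{HKWX} Q.~Han, M.~Khuri, G.~Weinstein and J.~Xiong, \emph{Kerr black hole uniqueness}, arXiv:2608.23325.

\bibitem{Hintz} P.~Hintz, \emph{Gluing small black holes along timelike geodesics I--III}, preprints (2023--2024).

\bibitem{HLZ} Y.~Huang, J.~Li and X.-P.~Zhu, \emph{Nonexistence of multiple black holes in stationary analytic vacuum spacetimes}, arXiv:2611.03766.

\bibitem{Klein} C.~Klein, \emph{Binary black hole spacetimes with a helical Killing vector}, Phys. Rev. D \textbf{70} (2004), 124026.

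\bibitem{MOT} Y.~Mao, S.-J.~Oh and Z.~Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.

\bibitem{Nishida} T.~Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. \textbf{12} (1977), 629--633.

\bibitem{Schild} A.~Schild, \emph{Electromagnetic two-body problem}, Phys. Rev. \textbf{131} (1963), 2762--2766.

\bibitem{Torre} C.~G.~Torre, \emph{The helically reduced wave equation as a symmetric-positive system}, J. Math. Phys. \textbf{44} (2003), 6223--6232.

\end{thebibliography}

\end{document}
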